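\documentclass[11pt, a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym,theorem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]

\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^{n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Pg}{P^n_{g_0}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\title{Bi-Lipschitz uniformization of conformal metrics on $\rn$ with finite total $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We investigate the metrics $e^{2u}|dx|^2$ given by normal solutions to
$$(-\Delta)^{\frac n2}u=Qe^{nu}\quad\text{in }\rn,\qquad \alpha^\pm:=\frac{2}{(n-1)!|S^n|}\int_{\rn}Q^\pm e^{nu}dx<\infty,$$
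in any dimension $n\ge2$, even or odd. We prove that for $\alpha^+<1$ such a metric is bi-Lipschitz equivalent to the Euclidean one, with a constant depending only on $\alpha^+$ and $\alpha^-$. The threshold is sharp. Such a bound was obtained by Bonk-Lang for $n=2$, and by Bonk-Heinonen-Saksman in higher dimension when $\alpha^++\alpha^-$ is small. For $Q\ge0$ we show that the least distortion is exactly $1/(1-\alpha^+)$. We also solve the quasiconformal Jacobian problem for the exponentials of logarithmic potentials of finite signed measures, and we prove a version of the main result on closed manifolds.
\end{abstract}

\section{Introduction to the problem}

We are concerned with the Liouville type equation
\begin{equation}\label{main-eq}
(-\Delta)^{\frac n2}u=Qe^{nu}\quad\text{in }\rn,
\end{equation}
where $n\ge2$, the functions $u$ and $Q=Q^+-Q^-$ are continuous, and
\begin{equation}\label{total}
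\alpha^\pm:=\frac1{\gamma_n}\int_{\rn}Q^\pm e^{nu}dx<\infty,\qquad \gamma_n:=\frac{(n-1)!}{2}|S^n|.
\end{equation}
We write $\alpha:=\alpha^+-\alpha^-$. For a finite signed Borel measure $\mu$ on $\rn$, with total variation $\|\mu\|$, the logarithmic potential
$$u_\mu(x):=\int_{\rn}\log\frac{1+|p|}{|x-p|}\,d\mu(p)$$
converges absolutely for almost every $x$. Since $\frac1{\gamma_n}\log\frac1{|x|}$ is a fundamental solution of $(-\Delta)^{\frac n2}$, the following notion makes sense in odd as well as in even dimension.

\begin{defn}
We call $u$ a normal solution of \eqref{main-eq}-\eqref{total} if $u-u_\mu$ is constant, where $d\mu=\frac1{\gamma_n}Qe^{nu}dx$.
\end{defn}

The metric $g_u:=e^{2u}|dx|^2$ has $Q$-curvature $Q$ and total $Q$-curvature $\alpha\gamma_n$. The model example is $u=-\alpha\log|x|$, where $\mu$ is a Dirac mass. For $\alpha<1$ it gives the cone over a sphere of radius $1-\alpha$, and for $\alpha=1$ a cylinder. Normality follows from natural geometric assumptions, for instance from completeness together with nonnegative scalar curvature near infinity, see A. Chang, J. Qing and P. Yang \cite{CQY} for $n=4$.

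Normal solutions also underlie the theory of constant $Q$-curvature. By the results of C.-S. Lin \cite{Lin}, L. Martinazzi \cite{LM} and A. Hyder \cite{Hyd2}, every finite volume solution with $Q=(n-1)!$ is the sum of $u_\mu$ and a polynomial. In the converse direction, after the works of J. Wei-D. Ye \cite{WY} and A. Hyder-L. Martinazzi \cite{HM} in even dimension, A. Hyder proved:

\medskip
\noindent\textbf{Theorem A (\cite{Hyd1})}
\emph{Let $n\ge3$ be odd, let $\alpha\in(-\infty,0)\cup(0,2)$, and let $P$ be a polynomial of degree at most $n-1$ which tends to $+\infty$ at infinity. Then \eqref{main-eq} with $Q=\sign(\alpha)(n-1)!$ has a smooth solution of volume $V=\frac{|\alpha|}{2}|S^n|$ such that
$$u(x)+P(x)=-\alpha\log|x|+C+o(1)\quad\text{as }|x|\to\infty.$$}

Here $u+P$ is a normal solution with curvature $\pm(n-1)!e^{-nP}$, and for $\alpha<1$ its metric is asymptotic to the model cone. An expansion of this kind describes one metric near infinity. Our question is whether the numbers $\alpha^\pm$ control the whole metric, at all places and scales. They do not control the conformal factor, since the logarithmic potential of an $L^1$ function can be unbounded near every point, so that a change of coordinates has to be allowed.

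\begin{defn}
The distortion $\D(g)\in[1,\infty]$ of a metric $g$ on $\rn$ is the infimum of the numbers $D$ for which there is a bijection $f:\rn\to\rn$ with
\begin{equation}\label{bilip}
d_g(x,y)\le|f(x)-f(y)|\le D\,d_g(x,y)\quad\text{for all }x,y\in\rn.
\end{equation}
\end{defn}

For surfaces the question was settled by M. Bonk and U. Lang, following earlier results of T. Toro \cite{Toro}, S. M\"uller-V. \v Sver\'ak \cite{MS} and J. Fu \cite{Fu}. In our setting their theorem reads:

\medskip
\noindent\textbf{Theorem B (\cite{BL})}
\emph{If $n=2$ and $u$ is a normal solution with $\alpha^+<1$, then $\D(g_u)\le\frac{1+\alpha^-}{1-\alpha^+}$.}
\medskip

The proof uses the geometry of polyhedral surfaces. In higher dimension M. Bonk, J. Heinonen and E. Saksman obtained a perturbative result by means of quasiconformal flows.

\medskip
\noindent\textbf{Theorem C (\cite{BHS})}
\emph{For every $n\ge2$ there is $\varepsilon(n)>0$ with the following property. If $\|\mu\|<\varepsilon(n)$ and $\int\log(1+|p|)d|\mu|(p)<\infty$, then $e^{nu_\mu}$ is comparable to the Jacobian of a quasiconformal map of $\rn$, with constants depending only on $n$. For a normal solution with such a measure $\mu$ one has $\D(g_u)\le C(n)$.}
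\medskip

Y. Wang reached the threshold of Theorem B for two weaker conclusions.

\medskip
\noindent\textbf{Theorem D (\cite{W1}, \cite{W2})}
\emph{Let $n\ge4$ be even and let $u$ be a smooth normal solution with $g_u$ complete. If $\alpha<1$, then $\D(g_u)$ is finite, with a bound which depends on $u$. If $\alpha^+<1$, then there is $I=I(n,\alpha^+,\alpha^-)$ such that
\begin{equation}\label{iso}
|\Omega|_{g_u}^{\frac{n-1}{n}}\le I\,|\partial\Omega|_{g_u}
\end{equation}
for every smooth bounded domain $\Omega$.}
\medskip

The second part is proven by showing that $e^{nu}$ is a strong $A_\infty$ weight in the sense of G. David and S. Semmes \cite{DS}. This property does not in general produce bi-Lipschitz coordinates, see \cite{Sem}. The problem of extending Theorem C to the full range of Theorem B goes back to \cite{BHS}, and to our knowledge it has remained open for every $n\ge3$. Our main result solves it.

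\begin{thm}\label{thm-1}
Let $n\ge2$ and let $u$ be a normal solution of \eqref{main-eq}-\eqref{total} with $\alpha^+<1$. Then
$$\log\D(g_u)\le4\left(\exp\Big(\frac{\alpha^++\alpha^-}{1-\alpha^+}\Big)-1\right).$$
\end{thm}

The bound does not depend on the dimension. Every bi-Lipschitz invariant property of $\rn$ therefore holds for $g_u$ with uniform constants, and pointed Gromov-Hausdorff limits of such metrics, with $\alpha^-$ and $\frac{1}{1-\alpha^+}$ bounded, are again bi-Lipschitz copies of $\rn$.

The assumptions cannot be relaxed. If $Q\ge0$ and $\alpha=1$, then $\D(g_u)=\infty$ by Theorem \ref{thm-3} below. For $n\ge3$ the function $u=|x|^2$ is a solution with $Q=0$ which is not normal, and its metric is complete and has infinite distortion. On the other hand our constant is certainly not optimal, and we do not know whether the constant of Theorem B is valid for $n\ge3$ and arbitrary $Q$. For $Q\ge0$ it is, and in this case the distortion can be computed exactly.

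\begin{thm}\label{thm-2}
Let $n\ge2$ and let $u$ be a normal solution of \eqref{main-eq}-\eqref{total} with $Q\ge0$ and $\alpha<1$. Then
$$\D(g_u)=\frac1{1-\alpha}.$$
Up to a constant factor an optimal map is given by $\nabla F$, where $F\in C^2(\rn)$ is a convex function such that
\begin{equation}\label{hess}
D^2F=e^u(\mathrm{Id}-T),\qquad T(x)\ge0,\qquad \tr T(x)\le\alpha.
\end{equation}
\end{thm}

Thus for the solutions of Theorem A with positive curvature and $V<\frac12|S^n|$ the metric $g_{u+P}$ has distortion $|S^n|/(|S^n|-2V)$, whatever the polynomial $P$ is. Observe also that \eqref{hess} gives $|D^2F|\le e^u$ and $\det D^2F\ge(1-\alpha)e^{nu}$. The Euclidean isoperimetric inequality for $\nabla F(\Omega)$ then yields \eqref{iso} with the constant of the model cone; compare M. Li and X. Xu \cite{LX}.

\medskip

We next allow singular measures of arbitrarily large mass. A homeomorphism $f$ of $\rn$ is quasiconformal if
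$$\sup_{x\in\rn}\,\limsup_{r\to0}\frac{\max_{|y-x|=r}|f(y)-f(x)|}{\min_{|y-x|=r}|f(y)-f(x)|}<\infty.$$
Such a map is differentiable almost everywhere, and $J_f:=|\det Df|$ satisfies $|Df|^n\le KJ_f$ for some constant $K$. The measure $J_fdx$ is doubling, i.e. $0<\int_{B_{2r}(x)}J_f\le C\int_{B_r(x)}J_f<\infty$ for all balls, with $C=C(n,K)$, see \cite{Vai}, \cite{Geh}. If \eqref{bilip} holds for $g=g_u$, then $f$ is quasiconformal and $J_f$ is comparable to $e^{nu}$. The quasiconformal Jacobian problem of \cite{DS} asks which weights are comparable to some $J_f$. For the weights $e^{nu_\mu}$ we give a complete answer.

\begin{thm}\label{thm-3}
Let $n\ge2$ and let $\mu$ be a signed Borel measure on $\rn$ with $\|\mu\|\le\Lambda<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] There are a quasiconformal map $f$ of $\rn$ and constants $K,L$ such that $|Df|^n\le KJ_f$ and $L^{-1}e^{nu_\mu}\le J_f\le Le^{nu_\mu}$ almost everywhere.
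\item[(ii)] The measure $e^{nu_\mu}dx$ is doubling.
\item[(iii)] There are $\delta\in(0,1]$ and $A\ge0$ such that
\begin{equation}\label{cond}
\int_r^R\mu(B_s(x))\frac{ds}{s}\le(1-\delta)\log\frac Rr+A\quad\text{for all }x\in\rn,\ 0<r<R.
\end{equation}
\item[(iv)] $\mu(\rn)<1$, and $\mu(\{p\})<1$ for every $p\in\rn$.
\end{itemize}
The constants in (i), (ii) and (iii) depend only on each other and on $n$ and $\Lambda$.
\end{thm}

The proof also shows that, when the total absolute curvature is bounded, the distortion can be large only if the isoperimetric inequality degenerates.

\begin{thm}\label{thm-4}
Let $u$ be a normal solution of \eqref{main-eq}-\eqref{total} with $\alpha^++\alpha^-\le\Lambda$. If \eqref{iso} holds for all Euclidean balls, then $\D(g_u)\le C(n,\Lambda,I)$.
\end{thm}

Our last result concerns a closed manifold $(M,g_0)$ of dimension $n$, which need not be locally conformally flat. The $Q$-curvature of $g=e^{2w}g_0$ is given by
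\begin{equation}\label{closed}
\Pg w+Q_{g_0}=Q_ge^{nw},
\end{equation}
where $\Pg$ is the Paneitz (or critical GJMS) operator, with leading term $(-\Delta_{g_0})^{\frac n2}$. In the concentration-compactness theory of \eqref{closed} one uses that $e^{nw}$ is bounded in some $L^q$, $q>1$, as long as the curvature of small balls stays below $\gamma_n$, see H. Brezis-F. Merle \cite{BM} and A. Malchiodi \cite{Mal}. With only an $L^1$ bound on the curvature $w$ need not be bounded. We show that the metric is bounded nevertheless, after a change of coordinates.

\begin{thm}\label{thm-5}
Let $(M,g_0)$ be the round sphere $S^n$, $n\ge2$, or a closed connected manifold of even dimension $n$ such that $\ker\Pg$ consists of the constants. For all $\Lambda,r_0>0$ and $\delta\in(0,1]$ there is $L=L(M,g_0,\Lambda,r_0,\delta)$ with the following property. If $g=e^{2w}g_0$ is a smooth metric of volume $1$ with
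$$\int_M|Q_g|dV_g\le\Lambda\gamma_n,\qquad \int_BQ_g^+dV_g\le(1-\delta)\gamma_n$$
for every $g_0$-ball $B$ of radius $r_0$, then there is a homeomorphism $f$ of $M$, isotopic to the identity, such that
$$L^{-1}d_g(x,y)\le d_{g_0}(f(x),f(y))\le L\,d_g(x,y)\quad\text{for all }x,y\in M.$$
\end{thm}

We construct our maps by flowing along a superposition of radial vector fields, centered at the moving images of the points of $\mu$. This idea is due to \cite{BHS}, which builds on the work of H. M. Reimann \cite{Rei}. There the fields are built from the map constructed so far, their bounds deteriorate with its dilatation, and the smallness of $\mu$ closes the estimate. The new point is to prescribe the radial profiles in advance, from the distances which the map \emph{ought} to produce. The bounds on the fields then come from \eqref{cond} alone, and the error of the prediction satisfies a linear differential inequality, which cannot blow up. Theorem \ref{thm-2} is proven separately, by an explicit formula.

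%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm-1}, Theorem \ref{thm-3} and Theorem \ref{thm-4}}

For $x\in\rn$ and $r>0$ we introduce the potential at scale $r$,
$$m(x,r):=\int_{\rn}\log\frac{1+|p|}{\max\{r,|x-p|\}}\,d\mu(p).$$
The integrand is a bounded function of $p$, and Fubini's theorem gives
\begin{equation}\label{m-diff}
m(x,r)-m(x,R)=\int_r^R\mu(B_s(x))\frac{ds}{s}.
\end{equation}
As $r\to0$ we have $m(x,r)\to u_\mu(x)$ wherever $u_\mu(x)$ converges absolutely. The convergence is locally uniform if $\mu$ has a locally bounded density. All three theorems will be derived from the next one.

\begin{thm}\label{thm-flow}
Assume that $\|\mu\|\le\Lambda$ and that \eqref{cond} holds. Then there is a homeomorphism $f$ of $\rn$ onto itself such that for all $x\ne y$
\begin{equation}\label{two-point}
\left|\log\frac{|f(x)-f(y)|}{|x-y|}-m(x,|x-y|)\right|\le E_0:=(A+2)\big(e^{\Lambda/\delta}-1\big).
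\end{equation}
\end{thm}

Suppose for the moment that $\mu$ comes from a normal solution $u$. Since $\D$ is scale invariant we may take $u=u_\mu$. By \eqref{two-point} the map $f$ is locally bi-Lipschitz for the Euclidean distance, so that $f$ and $f^{-1}$ preserve the class of Lipschitz curves. Along such a curve $c$ we have almost everywhere
$$e^{-E_0}e^{u(c)}|c'|\le|(f\circ c)'|\le e^{E_0}e^{u(c)}|c'|.$$
Integrating, and minimizing over the curves with given end points, we obtain
\begin{equation}\label{dist}
\D(g_u)\le e^{2E_0}.
\end{equation}

\noindent\emph{Proof of Theorem \ref{thm-1}.}
As $\mu(B_s(x))\le\alpha^+$, condition \eqref{cond} holds with $\delta=1-\alpha^+$ and $A=0$. Apply \eqref{dist} with $\Lambda=\alpha^++\alpha^-$.
\hfill$\square$
\medskip

\noindent\emph{Proof of Theorem \ref{thm-3}.}
(iii)$\Rightarrow$(i). By \eqref{two-point} the quotient in the definition of quasiconformality is at most $e^{2E_0}$. At a point $x$ where $f$ is differentiable and $m(x,r)\to u_\mu(x)$, the singular values of $Df(x)$ lie between $e^{u_\mu(x)-E_0}$ and $e^{u_\mu(x)+E_0}$. This gives (i).

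(i)$\Rightarrow$(ii) is the doubling property of $J_f$ recalled in the introduction.

(ii)$\Rightarrow$(iii). Fix $x$ and set $\V(r):=\int_{B_r(x)}e^{nu_\mu}dy$. We claim that for $0<r<R$
\begin{equation}\label{vol}
\V(r)\le C\Big(\frac rR\Big)^{n\delta}\V(R)\quad\text{and}\quad \V(R)\le CR^ne^{nm(x,R)},
\end{equation}
where $C$ and $\delta\in(0,1]$ depend only on $n$, $\Lambda$ and the doubling constant. The shell $B_{2r}(x)\setminus B_r(x)$ contains a ball of radius $r/2$, whose measure is at least $c\V(r)$ by doubling. Hence $\V(2r)\ge(1+c)\V(r)$, and iteration gives the first inequality. Next let $J$ and $\eta$ be as in Lemma \ref{lem-vol}. The shell $\{y:|y-x|\in J\}$ has measure at most $CR^ne^{nm(x,R)}$ and contains a ball of radius $\eta R/2$, so that doubling gives the second inequality.

Together with the lower bound of Lemma \ref{lem-vol}, \eqref{vol} implies
$$r^ne^{nm(x,r)}\le C\Big(\frac rR\Big)^{n\delta}R^ne^{nm(x,R)},$$
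which is \eqref{cond} in view of \eqref{m-diff}.

(iii)$\Rightarrow$(iv). Divide \eqref{cond} by $\log\frac Rr$ and let $R\to\infty$, respectively $r\to0$.

(iv)$\Rightarrow$(iii). Only finitely many atoms have mass larger than $\frac12$. So there is $\delta\in(0,\frac12]$ such that $\mu(\rn)\le1-2\delta$ and $\mu^+(\{p\})\le1-2\delta$ for all $p$. Choose $R_0$ with $|\mu|(\rn\setminus B_{R_0}(0))\le\delta$. Every point has a neighborhood of $\mu^+$-measure at most $1-\delta$, and by compactness there is $r_0>0$ such that $\mu^+(B_{r_0}(x))\le1-\delta$ for all $x\in\rn$. If $s\le|x|-R_0$ the ball $B_s(x)$ misses $B_{R_0}(0)$, and if $s\ge|x|+R_0$ it contains it. In both cases $\mu(B_s(x))\le1-\delta$. Thus this inequality can fail only for $s$ in a subinterval of $[r_0,\infty)$ of length $2R_0$, and \eqref{cond} holds with $A=2\Lambda R_0/r_0$.
\hfill$\square$
\medskip

\noindent\emph{Proof of Theorem \ref{thm-4}.}
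With $\V$ as above, \eqref{iso} and H\"older's inequality give
$$\V(s)\le C(n,I)\,s\int_{\partial B_s(x)}e^{nu_\mu}d\sigma=C(n,I)\,s\V'(s).$$
Integration yields the first inequality in \eqref{vol}. Taking $s\in J$, with $J$ as in Lemma \ref{lem-vol}, we get the second one. As before \eqref{cond} follows, and we conclude with \eqref{dist}.
\hfill$\square$
\medskip

We turn to Theorem \ref{thm-flow}. The only property of radial vector fields which we need is that they act on each pair of points almost like a dilation.

\begin{lem}\label{lem-radial}
Let $\psi:\R\to\R$ be bounded and $\kappa$-Lipschitz. Set $X(z):=\psi(\log|z|)z$ for $z\in\R^d\setminus\{0\}$ and $X(0):=0$. Then for $z\ne z'$
$$\big|X(z)-X(z')-\psi\big(\log\max\{|z|,|z'|\}\big)(z-z')\big|\le\kappa|z-z'|.$$
\end{lem}
\begin{proof}
We may assume $|z|\ge|z'|>0$, since the left-hand side vanishes for $z'=0$. It then equals
$$|z'|\,\big|\psi(\log|z|)-\psi(\log|z'|)\big|\le\kappa|z'|\log\frac{|z|}{|z'|}\le\kappa(|z|-|z'|).$$
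\end{proof}

\noindent\emph{Proof of Theorem \ref{thm-flow}.}
In the first three steps we only use the scales between $e^a$ and $e^b$, where $a<b$ are fixed.

\medskip
\noindent\emph{Step 1: the profiles.} The function
$$k(s):=\min\{(b-s)^+,\,b-a\}$$
is $1$-Lipschitz, with $k'=-1$ on $(a,b)$ and $k'=0$ outside $[a,b]$. Define
$$h_x(s):=\int k\big(\log\max\{e^s,|x-p|\}\big)\,d\mu(p).$$
Then $|h_x(s)|\le\Lambda(b-a)$ and $|h_x(s)-h_{x'}(s')|\le\Lambda(e^{-a}|x-x'|+|s-s'|)$. For $s<s'$ Fubini's theorem and \eqref{cond} give
\begin{equation}\label{h-cond}
h_x(s)-h_x(s')=\int_{(s,s')\cap(a,b)}\mu(B_{e^\tau}(x))\,d\tau\le(1-\delta)(s'-s)+A.
\end{equation}
The function
$$\tilde h_x(s):=\sup_{\tau\ge0}\big(h_x(s-\tau)-(1-\delta)\tau\big)$$
has the same bound and the same Lipschitz constants as $h_x(s)$. By \eqref{h-cond}
\begin{equation}\label{h-tilde}
h_x\le\tilde h_x\le h_x+A,
\end{equation}
and $\tilde h_x(s)+(1-\delta)s=\sup_{\tau\le s}(h_x(\tau)+(1-\delta)\tau)$ is nondecreasing in $s$. Therefore for $t\in[0,1]$ the function
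$$H_{t,p}(s):=s+t\,\tilde h_p(s)$$
satisfies $H_{t,p}(s')-H_{t,p}(s)\ge\delta(s'-s)$ for $s<s'$. It is an increasing homeomorphism of $\R$ with $\frac1\delta$-Lipschitz inverse. It plays the role of the prediction: a point at distance $e^s$ from $p$ should be, at time $t$, at distance about $e^{H_{t,p}(s)}$ from the image of $p$. We set
$$\psi_{t,p}:=k\circ H_{t,p}^{-1},\qquad X_{t,p}(z):=\psi_{t,p}(\log|z|)\,z,\qquad X_{t,p}(0):=0.$$
The function $\psi_{t,p}$ is $\frac1\delta$-Lipschitz, takes values in $[0,b-a]$ and vanishes for $s\ge b+\Lambda(b-a)$. Moreover
$$\sup|\psi_{t,p}-\psi_{t',p'}|\le\sup|H_{t,p}^{-1}-H_{t',p'}^{-1}|\le\frac1\delta\sup|H_{t,p}-H_{t',p'}|.$$
With Lemma \ref{lem-radial} we see that $X_{t,p}(z)$ is a bounded Lipschitz function of $(t,p,z)$, with constants depending on $a$ and $b$.

\medskip
\noindent\emph{Step 2: the flow.} Consider the problem
\begin{equation}\label{flow}
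\partial_tf_t(x)=\int X_{t,p}\big(f_t(x)-f_t(p)\big)\,d\mu(p),\qquad f_0(x)=x.
\end{equation}
This is an ordinary differential equation for $f_t-\mathrm{id}$ in the Banach space of bounded continuous maps from $\rn$ to $\rn$. By Step 1 its right-hand side is globally Lipschitz, hence it has a $C^1$ solution on $[0,1]$. The maps $f_t$ are the flow of the vector field
\begin{equation}\label{field}
v_t(z):=\int X_{t,p}(z-f_t(p))\,d\mu(p),
\end{equation}
which is bounded, continuous in $(t,z)$ and uniformly Lipschitz in $z$. In particular each $f_t$ is a homeomorphism. For $x\ne y$ we define
$$e_t(x,y):=\log\frac{|f_t(x)-f_t(y)|}{|x-y|}-t\,h_x(\log|x-y|),\qquad E(t):=\sup_{x\ne y}|e_t(x,y)|.$$
We have $e_0=0$, and $|\partial_te_t|$ is bounded by a constant depending on $a$ and $b$. So $E$ is finite and continuous on $[0,1]$.

\medskip
\noindent\emph{Step 3: a bound independent of $a$ and $b$.} Fix $x\ne y$ and $t$, and write
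$$r_p:=\max\{|x-p|,|y-p|\},\qquad R_p:=\max\{|f_t(x)-f_t(p)|,|f_t(y)-f_t(p)|\}.$$
By \eqref{flow} and Lemma \ref{lem-radial}
\begin{equation}\label{est1}
\left|\partial_t\log|f_t(x)-f_t(y)|-\int\psi_{t,p}(\log R_p)\,d\mu(p)\right|\le\frac\Lambda\delta.
\end{equation}
For every point $q\ne p$ the bound $|e_t(p,q)|\le E(t)$ and \eqref{h-tilde} give
$$\big|\log|f_t(q)-f_t(p)|-H_{t,p}(\log|q-p|)\big|\le E(t)+A.$$
We use this for $q\in\{x,y\}\setminus\{p\}$ and take the maximum over $q$. Since $H_{t,p}$ is increasing we find $|\log R_p-H_{t,p}(\log r_p)|\le E(t)+A$. Now $\psi_{t,p}$ is $\frac1\delta$-Lipschitz and $\psi_{t,p}\circ H_{t,p}=k$, whence
\begin{equation}\label{est2}
|\psi_{t,p}(\log R_p)-k(\log r_p)|\le\frac{E(t)+A}{\delta}\quad\text{for every }p.
\end{equation}
Finally, by the triangle inequality the ratio of $r_p$ and $\max\{|x-y|,|x-p|\}$ lies in $[\frac12,2]$, so that
\begin{equation}\label{est3}
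\left|\int k(\log r_p)\,d\mu(p)-h_x(\log|x-y|)\right|\le\Lambda\log2\le\frac\Lambda\delta.
\end{equation}
Combining \eqref{est1}, \eqref{est2} and \eqref{est3} we arrive at
$$|\partial_te_t(x,y)|\le\frac\Lambda\delta\big(E(t)+A+2\big).$$
We integrate in $t$ and take the supremum over $x\ne y$. Gronwall's lemma then gives $E(1)\le E_0$.

\medskip
\noindent\emph{Step 4: removing the truncation.} For $N\in\mathbb N$ we apply the above with $a=-N$, $b=N$, and set
$$m_N(x,r):=h_x(\log r)-h_0(0)+m(0,1),\qquad f^N:=e^{m(0,1)-h_0(0)}\big(f_1-f_1(0)\big).$$
By Step 3, \eqref{two-point} holds with $f^N$ and $m_N$ in place of $f$ and $m$. The integrand of $h_x(\log r)-h_0(0)$ converges as $N\to\infty$ to
$$\log\frac{\max\{1,|p|\}}{\max\{r,|x-p|\}},$$
and it is dominated by the absolute value of this bounded function of $p$. Hence $m_N(x,r)\to m(x,r)$ for all $x$ and $r$, and $|m_N(x,1)-m(0,1)|\le\Lambda\log(1+|x|)$. By \eqref{h-cond} we have $m_N(x,r)\le m_N(x,1)+(1-\delta)\log\frac1r+A$ for $r\le1$, and therefore
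$$|f^N(x)-f^N(y)|\le C(1+|x|)^\Lambda|x-y|^\delta\quad\text{for }|x-y|\le1,$$
with $C$ independent of $N$. As $f^N(0)=0$, a subsequence converges locally uniformly to a continuous map $f$, which satisfies \eqref{two-point}. In particular $f$ is injective. It is also proper, because \eqref{two-point}, \eqref{m-diff} and \eqref{cond} give $|f(y)|\ge c|y|^\delta$ for $|y|\ge1$. So its image is closed. By invariance of domain $f$ is an open map, and hence a homeomorphism onto $\rn$.
\hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm-2}}

We may assume $u=u_\mu$ and $\alpha>0$. The measure $\mu$ is nonnegative, has mass $\alpha$ and has no atoms. For $t>0$ set
$$W(x,t):=\exp\left(\int_{\rn}\log\frac{1+|p|}{\sqrt{|x-p|^2+t}}\,d\mu(p)\right).$$
The function $F$ will be $-\frac12\int_0^\infty W(x,t)dt$, renormalized by an affine function. We were led to this formula by two known facts. Superpositions of radial convex functions have quasiconformal gradients, as exploited by L. Kovalev and D. Maldonado \cite{KM}, and a product of negative powers of distances is a superposition of radial functions by Feynman's parametrization, i.e. a Dirichlet average in the sense of \cite{Car}. The verification below uses neither of them.

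\begin{lem}\label{lem-F}
The function
$$F(x):=-\frac12\int_0^\infty\big(W(x,t)-W(0,t)-x\cdot\nabla_xW(0,t)\big)\,dt$$
belongs to $C^2(\rn)$ and satisfies \eqref{hess}.
\end{lem}
\begin{proof}
We abbreviate
$$z_p:=|x-p|^2,\quad \xi_p:=\frac{x-p}{z_p+t},\quad \bar\xi:=\int\xi_p\,d\mu(p),\quad \omega:=\int\frac{d\mu(p)}{z_p+t},\quad \beta:=\int\frac{z_p\,d\mu(p)}{z_p+t}.$$
For $t>0$ we can differentiate under the integral sign, and get
$$\partial_tW=-\frac12\omega W,\qquad \nabla_xW=-W\bar\xi,\qquad D_x\bar\xi=\omega\,\mathrm{Id}-2\int\xi_p\otimes\xi_p\,d\mu(p).$$
It follows that
\begin{equation}\label{D2W}
-\frac12D_x^2W=-\partial_tW\,\mathrm{Id}-S,\qquad S:=W\left(\int\xi_p\otimes\xi_p\,d\mu(p)+\frac12\,\bar\xi\otimes\bar\xi\right)\ge0.
\end{equation}
Since $(x-p)\cdot(x-q)\le\frac12(z_p+z_q)$ we have
$$|\bar\xi|^2\le\iint\frac{z_p+z_q}{2(z_p+t)(z_q+t)}\,d\mu(p)d\mu(q)=\beta\omega.$$
Moreover $\int|\xi_p|^2d\mu(p)=-\partial_t\beta$. Therefore
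\begin{equation}\label{trace}
\tr S\le-W\partial_t\beta+\frac12\beta\omega W=-\partial_t(\beta W).
\end{equation}
Both $W$ and $\beta$ are decreasing in $t$. As $t\to0$ they tend to $e^u$ and $\alpha$ respectively, and as $t\to\infty$ they tend to $0$. By Dini's theorem these limits are locally uniform in $x$. From \eqref{D2W} and \eqref{trace} we get $\frac12|D_x^2W|\le-\partial_t(W+\beta W)$, so that $\int_0^\infty D_x^2W\,dt$ converges absolutely and locally uniformly. By Taylor's formula $F$ is well defined and of class $C^2$, and
$$D^2F=e^u\,\mathrm{Id}-\int_0^\infty S\,dt,\qquad \int_0^\infty\tr S\,dt\le\alpha e^u.$$
\end{proof}

By Lemma \ref{lem-F} we have $(1-\alpha)e^u\,\mathrm{Id}\le D^2F\le e^u\,\mathrm{Id}$, so $\nabla F$ is an injective local diffeomorphism. From $|x-p|\le(1+|x|)(1+|p|)$ we get $e^{u(x)}\ge(1+|x|)^{-\alpha}$, and hence
$$\frac{x}{|x|}\cdot\nabla F(x)\ge(1-\alpha)\int_0^{|x|}\frac{ds}{(1+s)^{\alpha}}\to\infty\quad\text{as }|x|\to\infty.$$
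Thus $\nabla F$ is proper, and it is a $C^1$ diffeomorphism of $\rn$. Comparing lengths of curves we see that $\frac1{1-\alpha}\nabla F$ satisfies \eqref{bilip} with $D=\frac1{1-\alpha}$. The next lemma completes the proof of Theorem \ref{thm-2}.

\begin{lem}
If a bijection $f$ satisfies \eqref{bilip} for $g=g_u$, then $D\ge\frac1{1-\alpha}$.
\end{lem}
\begin{proof}
All balls in this proof are centered at the origin. Set
$$\theta(R):=Re^{m(0,R)},\qquad \ell(R):=d_g(0,\partial B_R).$$
By \eqref{m-diff} we have $\theta'(R)=(1-\mu(B_R))e^{m(0,R)}$, and $\theta(R)\to\infty$ since $\alpha<1$. For $|x|=R$
\begin{equation}\label{u-m}
u(x)-m(0,R)=\int\log\frac{\max\{R,|p|\}}{|x-p|}\,d\mu(p).
\end{equation}
The right-hand side is at least $\int\log\frac{\max\{R,|p|\}}{R+|p|}d\mu(p)$, which tends to $0$ as $R\to\infty$. Consequently
\begin{equation}\label{radius}
\ell(R)\ge\int_0^R\min_{\partial B_r}e^u\,dr\ge\frac{1-o(1)}{1-\alpha}\,\theta(R).
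\end{equation}
On the other hand, \eqref{u-m} and Jensen's inequality give
$$e^{(n-1)(u(x)-m(0,R))}\le\frac1\alpha\int\left(\frac{\max\{R,|p|\}}{|x-p|}\right)^{(n-1)\alpha}d\mu(p).$$
As $(n-1)\alpha<n-1$, the mean value of the last integrand over $x\in\partial B_R$ is bounded uniformly in $p$ and $R$. For fixed $p$ it tends to $1$ as $R\to\infty$. By dominated convergence
\begin{equation}\label{area}
|\partial B_R|_g\le(1+o(1))\,|S^{n-1}|\,\theta(R)^{n-1}.
\end{equation}
We may assume $f(0)=0$. The set $f(\partial B_R)$ is the boundary of a bounded neighborhood of $0$, and it lies outside $B_{\ell(R)}$. The radial projection maps it onto $\partial B_{\ell(R)}$ and is $1$-Lipschitz on it. Hence
$$|S^{n-1}|\,\ell(R)^{n-1}\le\mathcal H^{n-1}(f(\partial B_R))\le D^{n-1}|\partial B_R|_g.$$
Insert \eqref{radius} and \eqref{area} and let $R\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

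\section{Proof of Theorem \ref{thm-5}}

In this section $C$ depends only on $M,g_0,\Lambda,r_0$ and $\delta$. Fix a smooth embedding $M\subset\R^d$ with Euclidean diameter at most $1$. Then $d_{g_0}(x,y)$ is comparable to $|x-y|$. Under our assumptions $\Pg$ has a Green function $G$: for every smooth $w$, with $g_0$-mean value $\overline w$,
$$w(x)-\overline w=\int_MG(x,p)\Pg w(p)\,dV_{g_0}(p),\qquad \Big|\gamma_nG(x,p)-\log\frac1{|x-p|}\Big|\le C.$$
See \cite{CY} for $n=4$ and \cite{Ndi} for the general case; on the round sphere $\gamma_nG$ is, up to a constant, minus the logarithm of the chordal distance. With $d\mu:=\frac1{\gamma_n}Q_g\,dV_g$, equation \eqref{closed} gives
\begin{equation}\label{green}
\Big|w(x)-\overline w-\int_M\log\frac1{|x-p|}\,d\mu(p)\Big|\le C.
\end{equation}

We define $k$ and $h_x$, $x\in M$, as in Step 1 of the proof of Theorem \ref{thm-flow}, with $b=0$. For $s\le a$ we have $h_x(s)=\int\min\{\log\frac1{|x-p|},-a\}d\mu(p)$. Since $\mu$ has a bounded density, \eqref{green} allows us to fix $a<0$, depending on $g$, such that
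\begin{equation}\label{h-w}
|w(x)-\overline w-h_x(s)|\le C\quad\text{for all }x\in M,\ s\le a.
\end{equation}
There is $r_1\in(0,1)$, independent of $g$, such that $B_{r_1}(x)\cap M$ lies in a $g_0$-ball of radius $r_0$ for every $x\in M$. So \eqref{h-cond} holds with $A=\Lambda\log\frac1{r_1}$, and Step 1 provides $\psi_{t,p}$ and $X_{t,p}$ for $p\in M$. As $h_p(0)=0$, the number $H_{t,p}(0)$ lies in $[0,A]$, and $\psi_{t,p}$ vanishes there. Therefore
\begin{equation}\label{psi}
0\le\rho\,\psi_{t,p}(\log\rho)\le\frac\rho\delta\Big(A+\log\frac1\rho\Big)\le\frac{A+1}{\delta}\quad\text{for }0<\rho\le1.
\end{equation}

Let $\Pi(z)$ be the orthogonal projection of $\R^d$ onto $T_zM$, extended to a smooth compactly supported matrix field on $\R^d$. In place of \eqref{flow} we solve in $C^0(M,\R^d)$ the problem
$$\partial_tf_t(x)=\Pi(f_t(x))\,v_t(f_t(x)),\qquad f_0(x)=x,$$
with $v_t$ as in \eqref{field}. The right-hand side is again globally Lipschitz. The Lipschitz vector field $\Pi v_t$ is tangent to $M$, hence $(f_t)_{t\in[0,1]}$ is an isotopy of $M$.

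By \eqref{psi} and Lemma \ref{lem-normal}, applied with $q=f_t(p)$, the difference $v_t-\Pi v_t$ is $C$-Lipschitz on $M$. Thus \eqref{est1} holds for $x,y\in M$ with $C$ in place of $\Lambda/\delta$, while \eqref{est2} and \eqref{est3} are unchanged. We obtain $|\partial_te_t|\le C(E(t)+1)$, and so $E(1)\le C$. With \eqref{h-w} this means
$$\Big|\log\frac{d_{g_0}(f_1(x),f_1(y))}{d_{g_0}(x,y)}-w(x)+\overline w\Big|\le C\quad\text{for }0<|x-y|\le e^a.$$
Comparing lengths of curves as in the proof of \eqref{dist}, we conclude that $f_1$ is a $C$-bi-Lipschitz map from $(M,e^{-2\overline w}g)$ onto $(M,g_0)$. The first of these manifolds has volume $e^{-n\overline w}$. Hence $|\overline w|\le C$, and $f=f_1$ has the required properties.
\hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix}

\begin{lem}\label{lem-vol}
Let $n\ge2$ and $\|\mu\|\le\Lambda$. There are $C,\eta>0$, depending only on $n$ and $\Lambda$, such that for every $x\in\rn$ and $R>0$
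$$R^ne^{nm(x,R)}\le C\int_{B_R(x)}e^{nu_\mu}dy,$$
and there is an interval $J\subset(R,2R)$ of length $\eta R$ with
$$\int_{\partial B_s(x)}e^{nu_\mu}d\sigma\le CR^{n-1}e^{nm(x,R)}\quad\text{for }s\in J.$$
\end{lem}
\begin{proof}
We have
$$u_\mu(y)-m(x,R)=\int\Gamma(y,p)\,d\mu(p),\qquad \Gamma(y,p):=\log\frac{\max\{R,|x-p|\}}{|y-p|}.$$
The mean value of $|\Gamma(\cdot,p)|$ over $B_R(x)$ is at most $C(n)$, as one sees by treating the cases $|x-p|\ge2R$ and $|x-p|<2R$ separately. Jensen's inequality gives the first claim.

Let $N$ be the least integer larger than $4\Lambda$, and divide $B_{2R}(x)\setminus B_R(x)$ into $N$ concentric shells of equal width. One of them, say $U$, satisfies $|\mu|(U)\le\frac14$. Let $J$ be the middle third of the corresponding interval of radii, so that $\eta=\frac1{3N}$, and let $|y-x|\in J$. For $p\notin U$ we have $|y-p|\ge\eta R$, and hence $|\Gamma(y,p)|\le C$. For $p\in U$ we have $|y-p|\le4R$ and $-\log3\le\Gamma(y,p)\le\log\frac{4R}{|y-p|}$. Therefore
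$$u_\mu(y)-m(x,R)\le C+\int_U\log\frac{4R}{|y-p|}\,d\mu^+(p).$$
If $\mu^+(U)=0$ we are done. Otherwise Jensen's inequality yields
$$e^{n(u_\mu(y)-m(x,R))}\le\frac{C}{\mu^+(U)}\int_U\Big(\frac{4R}{|y-p|}\Big)^{\frac n4}d\mu^+(p).$$
Since $\frac n4<n-1$, integration over $y\in\partial B_s(x)$ gives the second claim.
\end{proof}

\begin{lem}\label{lem-normal}
Let $M\subset\R^d$ be a smooth closed submanifold of diameter at most $1$, and let $\Pi^\perp(z)$ be the orthogonal projection onto its normal space at $z$. Let $\psi$, $\kappa$ and $X$ be as in Lemma \ref{lem-radial}, and assume that $\rho|\psi(\log\rho)|\le\kappa'$ for $0<\rho\le1$. Then for all $q,z,z'\in M$
$$|\Pi^\perp(z)X(z-q)-\Pi^\perp(z')X(z'-q)|\le C(M)(\kappa+\kappa')|z-z'|.$$
\end{lem}
\begin{proof}
As $M$ is smooth and compact we have
$$|\Pi^\perp(z)(z-z')|\le C|z-z'|^2,\qquad |\Pi^\perp(z)-\Pi^\perp(z')|\le C|z-z'|.$$
Let $z\ne z'$ and $\rho:=\max\{|z-q|,|z'-q|\}$, so that $|z-z'|\le2\rho$. By Lemma \ref{lem-radial}
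$$\big|\Pi^\perp(z)\big(X(z-q)-X(z'-q)\big)\big|\le C|\psi(\log\rho)||z-z'|^2+\kappa|z-z'|\le(2C\kappa'+\kappa)|z-z'|.$$
The remaining term $(\Pi^\perp(z)-\Pi^\perp(z'))X(z'-q)$ has norm at most $C\kappa'|z-z'|$.
\end{proof}

\end{document}
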